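\documentclass[11pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{problem}[subsection]{Problem}

\newcommand\cA{\mathcal{A}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cM{\mathcal{M}}
\newcommand\cN{\mathcal{N}}
\newcommand\cO{\mathcal{O}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cT{\mathcal{T}}
\newcommand\cV{\mathcal{V}}
\newcommand\cW{\mathcal{W}}
\newcommand\cX{\mathcal{X}}
\newcommand\cY{\mathcal{Y}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\bA{\mathbb{A}}
\newcommand\CC{\mathbb{C}}
\newcommand\Gm{\mathbb{G}_m}
\newcommand\KK{\mathbb{K}}
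\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\fW{\mathfrak{W}}
\newcommand\tX{\widetilde{X}}
\newcommand\tD{\widetilde{D}}
\newcommand\hR{\widehat{R}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Nlc}{Nlc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dv}{div}
\newcommand\vol{\mathrm{vol}}

\begin{document}

\title{Integral points and affine lines on log Fano pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that integral points are potentially dense on every log Fano pair with normal crossings boundary over the function field of a curve in characteristic zero. The geometric reason is that the interior of such a pair is fibered over a torus, with $\bA^1$-connected general fibers.
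\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Fano manifolds were shown to be rationally connected by Campana \cite{Cam92} and Koll\'ar, Miyaoka and Mori \cite{KMM} in 1992. Together with the theorem of Graber, Harris and Starr \cite{GHS}, this implies that a Fano manifold over the function field of a curve has a Zariski dense set of rational points. The logarithmic counterpart concerns a {\em log Fano pair}: a projective manifold $X$ with a reduced normal crossings divisor $D$ such that $-(K_X+D)$ is ample. Rational points are replaced by integral points of $U=X\smallsetminus D$, and rational curves by affine lines in $U$. As a converse to Vojta's conjecture, one expects integral points to be potentially dense.

In \cite{HT}, Hassett and Tschinkel prove density when $D$ is smooth and its normal bundle is effective and nontrivial. Q.~Chen and Zhu \cite{CZ2} generalize this to $\bA^1$-connected pairs whose boundary is smooth, irreducible and rationally connected. Under stronger hypotheses, for instance for affine complete intersections of low degree, they obtain strong approximation \cite{CZ3}. On the geometric side, surfaces are treated in \cite{KM, Zhu}, and families of $\bA^1$-connected examples are given in \cite{CZ1}. Very recently J.-C.~Chen and Tseng \cite{CT1}, building on work of Guo and Xie \cite{GX}, proved a logarithmic bend-and-break theorem, which implies that $U$ is covered by affine lines. They also proved that klt log Fano orbifolds are Campana rationally connected \cite{CT2}; see \cite{Xu} for a related result. The corresponding statement for a reduced boundary is false: the complement of two lines in $\PP^2$ is $\bA^1\times\Gm$, and every affine line in it is contracted by a nonconstant unit.

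We show that units are the only obstruction. The units of $U$ define a morphism to a torus, and its general fibers are $\bA^1$-connected (Theorem \ref{Th:structure}). We deduce that integral points are potentially dense on {\em every} log Fano pair over the function field of a curve (Theorem \ref{Th:density}). A field extension is used only to make the components of $D$ geometrically irreducible. When $D$ is smooth we obtain the log Fano theorem of Hassett and Tschinkel, with their set of places, without any condition on the normal bundle.

The proof is organized around the smallest stratum $W$ of $D$. In Section \ref{sec:torus} we show that if the logarithmic tangent bundle fails to be positive, then there is a formal monomial along $W$ which extends to a unit on $U$. The extension comes from the connectedness of log canonical centers. In Section \ref{sec:comb} we smooth combs whose handle lies in the boundary, with no positivity assumption on the handle. This is used in Section \ref{sec:lines} to produce very free affine lines ending on $W$, and again in Section \ref{sec:density} to turn rational points of $W$ into integral points of $U$.

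Throughout, $k$ is an algebraically closed field of characteristic zero, and varieties are irreducible.

\section{Log Fano pairs: points and curves}\label{sec:setup}

\subsection{Integral points}
Let $B$ be a smooth projective curve over $k$, with function field $F$, and let $(X,D)$ be a log Fano pair over $F$, with $X$ geometrically connected. A {\em model} is a normal variety $\cX$, proper and flat over $B$ with generic fiber $X$, together with the closure $\cD$ of $D$. For a finite set $S\subset B$, an {\em $S$-integral point} is a section $s:B\to\cX$ with $s^{-1}(\cD)\subset S$. We call $S$ {\em admissible} if it is nonempty and if, over $B\smallsetminus S$, the total space $\cX$ is nonsingular and $\cD$ has simple normal crossings. Singular fibers are allowed outside an admissible set.

\begin{problem}\label{problem}
Are the $S$-integral points Zariski dense for some finite set $S$, possibly after a finite extension of $F$?
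\end{problem}

\begin{theorem}\label{Th:density}
Let $(X,D)$ be a log Fano pair over $F$ such that the components of $D$ are geometrically irreducible, and fix a model.
\begin{enumerate}
\item There is a finite set $S\subset B$ such that the $S$-integral points are Zariski dense.
\item If $D$ is smooth, or if $B=\PP^1$, then the $S$-integral points are Zariski dense for every admissible $S$.
\end{enumerate}
In particular Problem \ref{problem} has a positive answer for every log Fano pair.
\end{theorem}

When $D$ is smooth the hypothesis on its components is automatic, by Lemma \ref{lem:basic} below.

\subsection{Affine lines}
A variety $U$ over $k$ is {\em $\bA^1$-connected} if two general points lie on the image of a morphism $\bA^1\to U$.

\begin{theorem}\label{Th:structure}
Let $(X,D)$ be a log Fano pair over $k$, with $U=X\smallsetminus D$. Let $a:U\to T$ be the morphism to a torus given by a basis of $\cO(U)^*/k^*$. Then $a$ is dominant, and its general fiber is irreducible and $\bA^1$-connected. In particular, $U$ is $\bA^1$-connected if and only if the components of $D$ are linearly independent in $\Pic X$.
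\end{theorem}

\subsection{The general setup}
The natural compactifications of the fibers of $a$ have toric singularities, so we work in a larger class. Let $N$ be a lattice with dual $M$ and torus $T_N$, and let $\sigma\subset N_\RR$ be a strongly convex rational polyhedral cone of full dimension. Put
\[P=\sigma^\vee\cap M,\qquad \cA_\sigma=[\Spec k[P]/T_N].\]
A morphism $X\to\cA_\sigma$ consists of a multiplicative system of line bundles $L_m$, $m\in M$, with multiplicative sections $s_m$, $m\in P$. It defines a generalized Deligne--Faltings log structure in the sense of \cite{AC}. A local trivialization of the $L_m$ turns the sections into functions $u^m$, and we use the same notation for the resulting rational functions for all $m\in M$.

Suppose $X\to\cA_\sigma$ is smooth. Then $X$ is normal. Let $U$ be the preimage of the open point and $D$ its reduced complement. The sheaf $\Omega^{\log}_X$ of logarithmic differentials is locally free, with determinant $\cO(K_X+D)$ and dual $T^{\log}_X$. For a face $\tau$ of $\sigma$, let $X_\tau$ be the preimage of the corresponding orbit closure. It is smooth over $\cA_{\sigma/\tau}$, and there is an exact sequence
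\begin{equation}\label{eq:residue}
0\to\Omega^{\log}_{X_\tau}\to\Omega^{\log}_X|_{X_\tau}\to \bigl(M/(M\cap\tau^\perp)\bigr)\otimes\cO_{X_\tau}\to0.
\end{equation}
The pair $(X,D)$ is log canonical (lc), and its lc centers are the components of the $X_\tau$ with $\tau\neq0$. We write $W=X_\sigma$.

\begin{definition}
A {\em log Fano variety of type $\sigma$} is a projective variety $X$ with a smooth morphism to $\cA_\sigma$ such that $W\ne\emptyset$ and $-(K_X+D)$ is ample.
\end{definition}

We use the following results of Ambro and Fujino.

\begin{theorem}[{\cite[Theorems 8.1 and 9.1]{Fujino}}]\label{Th:Fujino}
Let $Y$ be a normal variety and $\Delta$ an effective $\QQ$-divisor with $K_Y+\Delta$ $\QQ$-Cartier. Let $\Nlc$ be the non-lc subscheme of $(Y,\Delta)$.
\begin{enumerate}
\item Let $f:Y\to Z$ be projective with $-(K_Y+\Delta)$ $f$-ample, and let $C$ be a reduced union of lc centers disjoint from $\Nlc$. Then $f_*\cO_Y\to f_*\cO_C\oplus f_*\cO_{\Nlc}$ is surjective.
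\item If $(Y,\Delta)$ is lc, then it has finitely many lc centers, the intersection of two of them is a union of lc centers, and a minimal lc center is normal.
\end{enumerate}
\end{theorem}

Given a log Fano variety $X$ of type $\sigma$, fix a projective regular subdivision of $\sigma$, containing an interior ray if $\sigma\ne0$. It defines a resolution $\mu:\tX\to X$ with simple normal crossings boundary $\tD$, and $\Omega^{\log}_{\tX}=\mu^*\Omega^{\log}_X$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item Let $X$ be log Fano of type $\sigma$. Then each $X_\tau$ is log Fano of type $\sigma/\tau$. In particular $W$ is a Fano manifold or a point, and it lies in every component of $D$. Every numerically trivial line bundle on $\tX$ or on $X$ is trivial.
\item A log Fano pair over $k$ has simple normal crossings, and is log Fano of type $\RR_{\ge0}^r$, where $r$ is the number of components of $D$.
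\end{enumerate}
\end{lemma}

\begin{proof}
In both cases every union of lc centers is connected, by Theorem \ref{Th:Fujino}.

(1) The scheme $X_\tau$ is connected and normal, and it is log Fano by \eqref{eq:residue}. If $m$ is interior to $\sigma^\vee$ and $\delta>0$ is small and rational, then $(X,D-\delta\dv s_m)$ is klt with ample anti-log-canonical divisor. Hence $X$ and $\tX$ are rationally connected \cite{Zhang}. So $\tX$ is simply connected and $H^1(\tX,\cO)=0$, which gives the last assertion.

(2) Any two lc centers meet, so there is a smallest one $W$, contained in all the others. It is a closed stratum, hence Fano, hence simply connected. Let $D_i$ be a component of $D$. Its normalization, with the induced boundary, is a log Fano pair. The preimage of $W$ in the normalization is therefore connected, and it is finite \'etale over $W$. Thus $D_i$ has a single branch along $W$. The singular locus of $D_i$ is a union of lc centers and does not contain $W$, so it is empty. The $D_i$ now define a smooth morphism to $[\bA^r/\Gm^r]$ whose closed fiber contains $W$.
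\end{proof}

\subsection{Residues and valuations}\label{ss:valuations}
Let $X$ be log Fano of type $\sigma$. Since $H^0(W,\Omega^j_W)=0$ for $j>0$, the sequence \eqref{eq:residue} shows that the map
\begin{equation}\label{eq:res-inj}
H^0\bigl(W,\textstyle\bigwedge^p\Omega^{\log}_X|_W\bigr)\to\bigwedge^pM_k
\end{equation}
is injective. We call the image of a logarithmic $p$-form its {\em residue}. A form with nonzero residue vanishes nowhere on $W$.

Let $R$ be the local ring of $X$ at the generic point of $W$. Its completion $\hR$ is isomorphic to $k(W)[[P]]$. A vector $v$ in the interior of $\sigma$ filters $R$ by the ideals $(u^m:m\in P,\ \langle m,v\rangle\geq j)$, with associated graded ring $k(W)[P]$. This defines a valuation $\ord_v$ on $k(X)$ and on $\Frac\hR$. The derivation $d:R\to\Omega^{\log}_X\otimes R$ respects the filtration. Consequently, if $h\in k(X)^*$ has initial form $\bar h\in k(W)(M)$, then $\dlog h$ has nonnegative order, and its part of order zero is $\dlog\bar h$.

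\section{The fibration over a torus}\label{sec:torus}

In this section $X$ is a log Fano variety of type $\sigma$ and dimension $n>0$.

\subsection{Vertical divisors}
The following proposition lets us pass from the formal neighborhood of $W$ to all of $X$. The use of Seidenberg's theorem in its proof follows the construction of log leaves of a foliation, see \cite{AD}.

\begin{proposition}\label{prop:vertical}
Let $\KK\subset k(X)$ be a subfield of transcendence degree $p\geq1$ over $k$, algebraically closed in $k(X)$. Assume that
\begin{itemize}
\item some $\omega\in\bigwedge^p\Omega_{\KK/k}$ is a global logarithmic form on $X$ with nonzero residue, and
\item $\ord_c$ is trivial on $\KK$ for some $c\in N$ in the interior of $\sigma$.
\end{itemize}
Then:
\begin{enumerate}
\item every prime divisor $G\subset X$ whose valuation is nontrivial on $\KK$ contains $W$;
\item $\KK$ is algebraically closed in $\Frac\hR$.
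\end{enumerate}
\end{proposition}

\begin{proof}
Put $q=n-p\geq1$. Choose a smooth model $Z$ of $\KK$. For (1), choose it so that $\ord_G|_\KK$, which is divisorial, is centered on a prime divisor $\Theta$; for (2) take $\Theta=\emptyset$. Let $X'$ be the normalization of the closure of the graph in $X\times Z$, with projections $e:X'\to X$ and $f:X'\to Z$. Then $f$ is projective and $f_*\cO_{X'}=\cO_Z$.

We shrink $Z$, keeping the generic point of $\Theta$, so that $Z$ is affine, $f$ is flat, $\Theta$ is smooth with equation $\theta$, and $\theta^{-b}\omega$ generates $\cO(K_Z+\Theta)$ for some $b\in\ZZ$. Define $\Delta$ by
\[K_{X'}+\Delta=e^*(K_X+D)+b\,f^*\Theta.\]
Since $X'\to X\times Z$ is finite, $-(K_{X'}+\Delta)$ is $f$-ample. Shrinking again, we may assume that every component of $\Delta$ dominates $Z$ or $\Theta$.

Let $\Gamma$ be a prime divisor over $X'$, with uniformizer $\pi$. For a rational form $\eta$, let $o_\Gamma(\eta)$ be the largest $j$ such that $\pi^{-j}\eta$ is logarithmic at the generic point of $\Gamma$. Let $\vol$ be a generator of $\cO(K_X+D)$ at the center of $\Gamma$ on $X$. The log discrepancy of $\Gamma$ for $(X',\Delta)$ is
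\[A(\Gamma)=o_\Gamma(\vol)-b\ord_\Gamma\theta.\]
Logarithmic forms pull back to logarithmic forms, so $o_\Gamma(\omega)\geq b\ord_\Gamma\theta$.

{\em Step 1: $\Delta$ is effective, and every prime divisor of $X'$ dominating $\Theta$ has coefficient at least $1$.} Let $\Gamma\subset X'$ be a prime divisor dominating $Z$ or $\Theta$. Choose an affine open subset $X_1\subset X$ meeting $e(\Gamma)$ on which $\vol$ is a generator. For $x_i\in k(X)$ put
\[\nu(x_1,\dots,x_q)=\frac{\omega\wedge dx_1\wedge\dots\wedge dx_q}{\vol}.\]
This is a $\KK$-linear derivation in each variable, and it maps $\cO(X_1)^q$ to $\cO(X_1)$. The field $k(\Gamma)$ is algebraic over the field generated by the images of $\cO(X_1)$ and $\cO(Z)$.

If $\Gamma$ dominates $\Theta$, choose $x_1,\dots,x_q\in\cO(X_1)$ whose restrictions to $\Gamma$ are algebraically independent over $k(\Theta)$. The numerator of $\nu(x_1,\dots,x_q)$ then has $o_\Gamma$ equal to $b\ord_\Gamma\theta$. As $\nu(x_1,\dots,x_q)$ is regular, $A(\Gamma)\le0$.

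If $\Gamma$ dominates $Z$, choose $x_2,\dots,x_q\in\cO(X_1)$ whose restrictions are algebraically independent over $\KK$. The derivation $\nu(-,x_2,\dots,x_q)$ preserves the ring generated by $\cO(X_1)$ and $\cO(Z)$. In characteristic zero a derivation of a finitely generated domain preserves its normalization \cite{Seidenberg}. Hence $\nu(\pi,x_2,\dots,x_q)$ is regular along $\Gamma$. Its numerator has $o_\Gamma=1$, so $A(\Gamma)\le1$.

{\em Step 2: $(X',\Delta)$ is lc near $e^{-1}(W)$, and every lc center contained in $e^{-1}(W)$ dominates $W$.} On a neighborhood of $W$ the form $\omega$ vanishes nowhere, so locally $\vol=\omega\wedge\eta$ with $\eta$ logarithmic. For $\Gamma$ centered in this neighborhood we get $o_\Gamma(\vol)\geq o_\Gamma(\omega)$, hence $A(\Gamma)\geq0$.

Suppose the center of $\Gamma$ on $X$ is a proper subvariety of $W$. At a general point of the center, choose a function $y$ vanishing on the center and with $d(y|_W)\neq0$ at that point. Since $\omega$ has nonzero residue, $\omega\wedge dy$ is nonzero there. So $\vol=\omega\wedge dy\wedge\eta'$ with $\eta'$ logarithmic. As $o_\Gamma(dy)\geq\ord_\Gamma y>0$, we get $A(\Gamma)>0$.

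{\em Step 3: connectedness.} The divisor of the valuation $\ord_c$ has log discrepancy zero, lies over $W$, and dominates $Z$. Let $C$ be minimal among the lc centers which lie in $e^{-1}(W)$ and dominate $Z$. By Step 2 it is disjoint from $\Nlc$, so
\[\cO_Z\to f_*\cO_C\oplus f_*\cO_{\Nlc}\]
is surjective. The first component is injective. Therefore $\Nlc=\emptyset$ and $f_*\cO_C=\cO_Z$.

In case (1), the strict transform $G'$ of $G$ is now an lc center, by Step 1. The same argument applied to $C\cup G'$ shows that $C$ and $G'$ cannot be disjoint. A component of $C\cap G'$ is an lc center in $e^{-1}(W)$, so it dominates $W$. Thus $W\subset G$.

For (2), note that $C$ is a minimal lc center over a dense open subset of $Z$, so it is normal there. Since $f_*\cO_C=\cO_Z$, the field $\KK$ is algebraically closed in $k(C)$. The local ring $R'$ of $X'$ at the generic point of $C$ dominates $R$ and contains $\KK$. As $R\to\hR$ is a regular homomorphism, $R'\otimes_R\hR$ is a normal subring of $\Frac\hR$ containing $\hR$. It therefore contains every element of $\Frac\hR$ which is algebraic over $\KK$. It also has a $\KK$-algebra homomorphism to $k(C)$. So every such element lies in $\KK$.
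\end{proof}

\subsection{The case without units}
We need two theorems of Campana and P\u aun \cite[Theorems 1.1 and 1.3]{CP}. Let $Y$ be a projective manifold.
\begin{itemize}
\item[(CP1)] A foliation on $Y$ whose minimal slope with respect to a movable curve class is positive has algebraic leaves.
\item[(CP2)] Let $\Delta$ be a $\QQ$-divisor with simple normal crossings support and coefficients in $[0,1]$, with $K_Y+\Delta$ pseudoeffective. Let $\pi^*\Omega^1(Y,\Delta)$ be the orbifold cotangent bundle on an adapted finite cover $\pi$. Then each of its quotients has nonnegative degree on $\pi^*\alpha$, for every movable class $\alpha$ on $Y$.
\end{itemize}
The bundle in (CP2) contains $\pi^*\Omega^1_Y(\log\lfloor\Delta\rfloor)$ and has first Chern class $\pi^*(K_Y+\Delta)$. The foliation in Step 1 below is of the kind Campana uses to construct the slope rational quotient \cite{Cam16}.

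\begin{proposition}\label{prop:ample}
Assume $\cO(U)^*=k^*$. Then there is a smooth projective curve in $\tX$, not contained in $\tD$, on which $T^{\log}_{\tX}$ is ample.
\end{proposition}

\begin{proof}
Fix an ample divisor $H$ on $\tX$. By the Mehta--Ramanathan restriction theorem, it suffices to show that all Harder--Narasimhan slopes of $T^{\log}_{\tX}$ with respect to $H$ are positive. We suppose they are not, and construct a nonconstant unit.

{\em Step 1: a logarithmic form.} Let $\cF\subset T^{\log}_{\tX}$ be the part of the filtration with positive slopes. It is nonzero, since $T^{\log}_{\tX}$ has positive degree. The quotient $\cQ$ has rank $p\geq1$ and nonpositive slopes. The map $\bigwedge^2\cF\to\cQ$ given by the Lie bracket vanishes by comparison of slopes. So the saturation of $\cF$ in $T_{\tX}$ is a foliation with positive minimal slope. By (CP1) its field $\KK$ of rational first integrals has transcendence degree $p$. This field is algebraically closed in $k(X)$.

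Take $j\gg0$ and a general $H'\in|-j\mu^*(K_X+D)|$, and apply (CP2) to $\Delta=\tD+H'/j$. The orbifold cotangent bundle has trivial first Chern class, so its subsheaf $\pi^*\cQ^\vee$ has nonpositive degree on each $\pi^*\alpha$. Hence $c_1(\cQ)$ is pseudoeffective \cite{BDPP}. Since $c_1(\cQ)\cdot H^{n-1}\le0$, it is numerically trivial, and $\det\cQ$ is trivial by Lemma \ref{lem:basic}.

We obtain a decomposable logarithmic $p$-form $\omega$ on $\tX$, without zeros in codimension one, whose kernel is $\cF$. Global logarithmic forms are closed. Writing $\omega=h\,dz_1\wedge\dots\wedge dz_p$ with $z_i\in\KK$, we see from $d\omega=0$ that $h\in\KK$. The form descends to $X$. It does not vanish identically on $W$, because either $W=X$ or a divisor of $\tX$ lies over $W$. By \eqref{eq:res-inj} its residue $\rho$ is nonzero; in particular $\sigma\neq0$. The residue is decomposable, so it spans $\bigwedge^pV$ for a $p$-dimensional subspace $V\subset M_k$.

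{\em Step 2: $V$ is rational.} Take $v$ in the interior of $\sigma$ with $\QQ$-linearly independent coordinates. Then $\ord_v$ has value group $M$ and residue field $k(W)$. Let $h\in\KK^*$ have initial form $\lambda u^m$, with $\lambda\in k(W)^*$. From $\dlog h\wedge\omega=0$ we get
\begin{equation}\label{eq:initial}
\dlog(\lambda u^m)\wedge\omega|_W=0.
\end{equation}
Taking residues gives $m\wedge\rho=0$, so $m\in V$. If $m=0$, then \eqref{eq:initial} gives $d\lambda\otimes\rho=0$, so $\lambda\in k$. Thus $\ord_v|_\KK$ has residue field $k$ and value group $M_\KK\subset V\cap M$. Abhyankar's inequality for $k(X)/\KK$ reads
\[\rk(M/M_\KK)+\dim W\le n-p.\]
Since $\rk M+\dim W=n$, the group $M_\KK$ has rank $p$ and spans $V$. Write $V_\RR$ for its real span.

{\em Step 3: $V_\RR\cap\sigma^\vee=0$.} Otherwise the image of $\sigma$ in $V_\RR^*$ is a proper cone of full dimension. It has a facet, defined by some nonzero $m\in V\cap P$. Let $\tau=\sigma\cap m^\perp$, and choose $v_2,\dots,v_p\in\tau\cap N$ whose images span the hyperplane of this facet. The contraction of $\rho$ with $v_2,\dots,v_p$ is $\kappa m$ for some $\kappa\in k^*$.

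By \eqref{eq:residue} the $v_i$ are sections of $T^{\log}_X|_{X_\tau}$. Contracting $\omega$ with them gives a section $\eta$ of $\Omega^{\log}_X|_{X_\tau}$ with residue $\kappa m$. Its image in the last term of \eqref{eq:residue} is constant, and is zero along $W$ because $m\in\tau^\perp$. So $\eta$ is a logarithmic $1$-form on $X_\tau$. Each boundary divisor of $X_\tau$ contains $W$, so the residues of $\eta$ along these divisors are the numbers $\kappa\langle m,e\rangle$, where $e$ runs over the primitive generators of $\sigma/\tau$. The integers $\langle m,e\rangle$ are nonnegative and not all zero. This contradicts the residue theorem on a general complete intersection curve in $X_\tau$.

{\em Step 4: linearization.} By Steps 2 and 3 there is $c\in N$ in the interior of $\sigma$ which annihilates $V$. By \eqref{eq:res-inj}, the contraction of $\omega|_W$ with $c$ is zero. Near $W$ the form $\omega$ is decomposable and nowhere zero, so its kernel is a subbundle of $T^{\log}_X$. Hence there is a logarithmic derivation $\xi$ of $R$ which lies in the kernel of $\omega$ and restricts to $c$ on $W$.

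The derivation $\xi$ kills $\KK$. On the $j$-th graded piece for $\ord_c$ it acts as multiplication by $j$. So a nonzero element of $\Frac\hR$ killed by $\xi$ has order zero. In particular $\ord_c$ is trivial on $\KK$, and Proposition \ref{prop:vertical} applies.

The eigenvalues on the graded pieces are distinct, so $\hR$ is the product of the eigenspaces of $\xi$. Lifting homogeneous elements to eigenvectors defines a ring embedding $k(W)[P]\to\hR$, and hence an embedding
\[\iota:k(W)(M)\to\Frac\hR.\]
For $m\in P$, the ideal $u^m\hR$ is closed and stable under $\xi$, so it contains $\iota(u^m)$. Comparing initial forms, we find that $\iota(u^m)/u^m$ is a unit of $\hR$. The same then holds for all $m\in M$. For $z\in\KK^*$ with $\ord_c$-initial form $\bar z$, the difference $z-\iota(\bar z)$ has positive order and is killed by $\xi$. Therefore $\iota(\bar z)=z$.

{\em Step 5: the unit.} By Step 2 there is a monomial $\lambda u^m$ with $m\ne0$ satisfying \eqref{eq:initial}. We regard $\omega|_W$ as a nonzero $p$-form on the field $k(W)(M)$. Let $z_1,\dots,z_p$ be a transcendence basis of $\KK$. The $\bar z_i$ are algebraically independent, and $\dlog\bar z_i\wedge\omega|_W=0$ by \S\ref{ss:valuations}. The $1$-forms whose product with a nonzero $p$-form vanishes form a space of dimension at most $p$. So $\dlog(\lambda u^m)$ is a linear combination of the $\dlog\bar z_i$, and $\lambda u^m$ is algebraic over $k(\bar z_1,\dots,\bar z_p)$.

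It follows that $g=\iota(\lambda u^m)$ is algebraic over $\KK$, and Proposition \ref{prop:vertical}(2) gives $g\in\KK$. The rational function $g/u^m$ is a unit of $\hR$, hence of $R$. By Proposition \ref{prop:vertical}(1), every component of $\dv g$ contains $W$, and is therefore a component of $D$. So $g$ is a unit on $U$. It is nonconstant because $m\neq0$.
\end{proof}

\subsection{The general case}\label{ss:fibers}
Let $M_0\subset M$ be the set of $m$ for which $L_m$ is trivial. It is a direct summand of $M$, by Lemma \ref{lem:basic}. A unit on $U$ is the product of a monomial and a unit of $R$, and every component of $D$ contains $W$. Hence $\cO(U)^*/k^*\cong M_0$. Choose a splitting $m\mapsto g_m$, and let
\[a:U\to T=\Spec k[M_0]\]
be the resulting morphism. Since $X$ is projective, $M_0\cap P=0$. So the cone $\sigma'=\sigma\cap M_0^\perp$, which we view in the lattice $N\cap M_0^\perp$, meets the interior of $\sigma$.

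We compactify the fibers of $a$ by a fine and saturated fiber product; as in \cite{AC}, the finiteness we need is that of saturation. Let $P'$ be the saturation of $P+M_0$ in $M$. Then $[\Spec k[P']/T_N]=\cA_{\sigma'}$, and we put
\[X^\natural=X\times_{\cA_\sigma}\cA_{\sigma'}.\]
This variety is smooth over $\cA_{\sigma'}$ and contains $U$, and $a$ extends to it. Since $k[P']$ is finite over $k[P+M_0]$, the morphism $X^\natural\to X\times T$ is finite. It identifies the smallest stratum of $X^\natural$ with $W\times T$. We write $X_t$ for the fiber of $X^\natural$ over a geometric point $t$ of $T$, and $U_t=a^{-1}(t)$.

\begin{proposition}\label{prop:fibers}
If $t$ is the geometric generic point of $T$, then $X_t$ is a log Fano variety of type $\sigma'$, and $U_t$ has no nonconstant units.
\end{proposition}

\begin{proof}
We may assume $M_0\ne0$. Choose the trivializations at the generic point of $W$ so that $u^m=g_m$ for $m\in M_0$. Let $c$ be a lattice point in the relative interior of $\sigma'$. Then $\KK=k(T)$ embeds in the residue field of $\ord_c$, which is a subfield of $k(W)(M)$. As $\KK$ is algebraically closed in $k(W)(M)$, it is algebraically closed in $k(X)$. So $X_t$ is irreducible.

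By generic smoothness on each stratum, and the fiberwise criterion over $\cA_{\sigma'}$, the morphism $X^\natural\to\cA_{\sigma'}\times T$ is smooth over a dense open subset of $T$. The log canonical divisor of $X_t$ is the pullback of $K_X+D$ under a finite morphism. This proves the first assertion.

Apply Proposition \ref{prop:vertical} to the product of the forms $\dlog g_m$, where $m$ runs over a basis of $M_0$. Let $h\in k[M_0]$ be irreducible. The proposition shows that the closure of each component of $\dv_U(h)$ contains $W$. The ideal $\mathfrak p=h\,k(W)[M]\cap k(W)[P]$ is prime, and homogeneous for the grading by $c$. So $\hR/\mathfrak p\hR$ is the completion of a positively graded domain, and is itself a domain. After inverting the monomials, $h$ therefore generates a prime ideal of $\hR$, and hence of $R$. It follows that $\dv_U(h)$ is reduced and irreducible.

Thus every prime divisor of $U$ which does not dominate $T$ is the divisor of a function on $T$. So every unit on the generic fiber of $a$ is an element of $\KK^*$ times a unit on $U$, and lies in $\KK^*$. A nonconstant unit on $U_t$ would come from a trivialization on $X_t$ of the line bundle attached to a nonzero element of $M/M_0$. This line bundle would already be trivial on the generic fiber of $X^\natural\to T$, which we have just excluded.
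\end{proof}

\section{Combs with handle in the boundary}\label{sec:comb}

\subsection{Setup}\label{ss:deform}
Let $B$ be a smooth projective curve over $k$. Let $\cY\to B$ be smooth, separated and of finite type, and let $\cE\subset\cY$ be a divisor which is smooth over $B$. Put $\cT=T_{\cY/B}(-\log\cE)$. As in \cite{Chen}, we regard $\cE$ as a line bundle with a section. This gives a smooth morphism $\cY\to B\times[\bA^1/\Gm]$ with relative tangent bundle $\cT$. Maps $f$ from a curve to $\cY$ over $B$, with $f^*\cE$ prescribed, are then sections of a smooth scheme over the curve. Their deformations and obstructions lie in $H^0(f^*\cT)$ and $H^1(f^*\cT)$. The same applies to several divisors with simple normal crossings, by taking fiber products \cite{AC}.

Hassett and Tschinkel \cite{HT} obtain integral points by deforming an unobstructed section of the boundary. We start instead from an arbitrary section. The obstruction space of our comb need not vanish, but it is killed by the smoothing parameter, which is enough for Newton's method. We choose the points of attachment as they do, using divisibility of the Jacobian.

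\begin{proposition}\label{prop:comb}
Let $x:B\to\cE$ be a section. Suppose that the geometric generic fiber of $\cY$ receives a map $\varphi$ from $\PP^1$ such that $\varphi(\infty)=x$, $\varphi^*\cE=\ell[\infty]$, and $\varphi^*\cT$ is ample. Let $o\in B$ be a point and $\Xi$ an effective divisor on $B$. Then there is a section $s:B\to\cY$ with
\[s^{-1}(\cE)=\{o\}\qquad\text{and}\qquad H^1(B,s^*\cT(-\Xi))=0.\]
\end{proposition}

\begin{proof}
Spread $\varphi$ out to a family $\Phi:\PP^1\times B'\to\cY$ with the same properties, where $B'$ is nonempty and \'etale over $B\smallsetminus\{o\}$. Put $\cV=x^*\cT$ and $\cN=x^*\cO(\cE)$. Take $d\gg0$ with $d\equiv\deg\cN \pmod{3\ell}$. The bundle $\cN^{-1}(d\,o)$ has a very ample $3\ell$-th root. So there are distinct points $b_i$ in the image of $B'$ and a rational section $\lambda$ of $\cN$ with
\begin{equation}\label{eq:teeth}
\dv\lambda=d\,o-3\ell\sum b_i,\qquad H^1\Bigl(B,\cV\bigl(\textstyle\sum b_i-\Xi\bigr)\Bigr)=0.
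\end{equation}

Let $\Sigma$ be the blowup of $B\times\Spec k[[\epsilon]]$ at the points $(b_i,0)$, with projection $\beta:\Sigma\to B$, and let $\Sigma_j$ be its reduction modulo $\epsilon^j$. Let $B_0$ be the strict transform of the special fiber, and $\tilde b_i$ that of $b_i\times\Spec k[[\epsilon]]$. The divisor $\Delta=3\ell B_0+d\,\beta^*o$ defines a morphism $\Sigma\to B\times[\bA^1/\Gm]$. The fiber product
\[\cZ=\Sigma\times_{B\times[\bA^1/\Gm]}\cY\]
is a smooth separated $\Sigma$-scheme, whose relative tangent bundle is the pullback of $\cT$. A section of $\cZ$ is a $B$-morphism to $\cY$ together with an isomorphism from the pullback of $(\cO(\cE),1)$ to $(\cO(\Delta),1)$.

{\em Step 1: a section $f_3$ over $\Sigma_3$.} Away from the exceptional curves we use the morphism $x\circ\beta$, and the isomorphism $\beta^*\cN\to\cO(\Delta)$ which sends $\lambda$ to $\epsilon^{-3\ell}$. Both canonical sections vanish modulo $\epsilon^3$, so this is a section of $\cZ$.

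Let $w$ be the coordinate on $\PP^1$. The local generator $w^\ell$ of $\Phi^*\cO(\cE)=\cO(\ell[\infty])$ restricts along $w=\infty$ to a generator $\nu$ of $\cN|_{B'}$. On an affine \'etale neighborhood $B_i\to B'$ of $b_i$ we can write $\lambda=h^{-3\ell}\nu$, with $h$ a uniformizer at $b_i$. We may assume that $b_i$ is the only zero of $h$, and the only point of $B_i$ lying over any of the $b_j$. On $\Sigma\times_BB_i$ the function $h/\epsilon$ is a morphism to $\PP^1$, with zero divisor $\tilde b_i$ and polar divisor $B_0$. Substitute $w=(h/\epsilon)^3$ in $\Phi$. The resulting morphism pulls $\cE$ back to $3\ell B_0=\Delta$, so it is a section of $\cZ$ over $\Sigma\times_BB_i$.

Away from the exceptional curve we have $w^{-1}\equiv0\pmod{\epsilon^3}$. So there, modulo $\epsilon^3$, this morphism is $x\circ\beta$. The isomorphism sends $\nu$ to $(h/\epsilon)^{3\ell}$, and hence $\lambda$ to $\epsilon^{-3\ell}$. The pieces therefore glue along this Nisnevich cover to a section $f_3$. Let $f_2$ be its restriction to $\Sigma_2$.

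{\em Step 2: $\epsilon$ kills $H^1(\Sigma_2,f_2^*\cT(-\beta^*\Xi))$ and $H^1(\Sigma_2,f_2^*\cT)$.} Since $\Phi^*\cT$ is ample on fibers, $H^1(\PP^1\times B_i,\cV^\vee\otimes\Phi^*\cT(-2))=0$. So the identity of $\cV$ along $w=\infty$ extends to a homomorphism $\cV\otimes\cO([0])\to\Phi^*\cT$. Its pullback is the identity modulo $\epsilon^3$ away from the exceptional curve. Put $\cG=\beta^*\cV(\sum\tilde b_i)\subset\beta^*\cV(3\sum\tilde b_i)$. By gluing we obtain a homomorphism $\cG|_{\Sigma_2}\to f_2^*\cT$ which is an isomorphism along $B_0$. Its cokernel has finite support. Since $H^1$ is right exact on $\Sigma$, it is enough to show that $\epsilon$ kills $H^1(\Sigma,\cG(-\beta^*\Xi))$.

The function $\epsilon$ vanishes on the exceptional curves, so multiplication by $\epsilon$ on $\cG(-\beta^*\Xi)$ factors through $\beta^*\bigl(\cV(\sum b_i-\Xi)\bigr)$. This sheaf has no $H^1$, by \eqref{eq:teeth}. The same argument applies with $\Xi$ replaced by $0$.

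{\em Step 3: iteration.} Let $f_j$ be a section over $\Sigma_j$ extending $f_2$, with $j\geq3$. The ideal of $\Sigma_{j-1}$ in $\Sigma_{j+1}$ has square zero and is isomorphic to $\cO_{\Sigma_2}$. So the obstruction to extending $f_j|_{\Sigma_{j-1}}$ to $\Sigma_{j+1}$ lies in $H^1(\Sigma_2,f_2^*\cT)$. Its reduction modulo $\epsilon$ is the obstruction to extending to $\Sigma_j$, which is zero. It is therefore divisible by $\epsilon$, and vanishes by Step 2. We obtain a section $f_{j+1}$ which agrees with $f_j$ modulo $\epsilon^{j-1}$.

The $f_j$ converge to a formal section. By Grothendieck's existence theorem it comes from a section $f:\Sigma\to\cZ$. The finite $k[[\epsilon]]$-module $Q=H^1(\Sigma,f^*\cT(-\beta^*\Xi))$ satisfies $\epsilon Q=\epsilon^2Q$ by Step 2, so $\epsilon Q=0$. On the generic fiber, $f$ is thus a section $s$ over $k((\epsilon))$ with $s^*\cE=d\,o$ and $H^1(s^*\cT(-\Xi))=0$. Such sections are parametrized by a scheme locally of finite type over $k$. It is nonempty, so it has a $k$-point.
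\end{proof}

\subsection{Filling in missing fibers}
In applications $\cY$ is given only over an open subset of $B$. We complete it by a dilatation, as in N\'eron's smoothening process.

\begin{lemma}\label{lem:fill}
Suppose $\cY$, $\cE$ and a section $x$ of $\cE$ are given over $B\smallsetminus S$, with $S$ finite. Then they extend over $B$, with the properties in \S\ref{ss:deform}. Suppose moreover that $\psi:\cY\to X$ is a morphism to a projective $k$-variety. Then the extension can be chosen so that $\psi$ extends, and contracts the fiber over each $o\in S$ to the point $(\psi\circ x)(o)$.
\end{lemma}

\begin{proof}
Let $z$ be a uniformizer of $\cO_{B,o}$, and $n$ the relative dimension. Take a small affine neighborhood $Y_1$ of $x$ in the generic fiber. Choose generators $y_1,\dots,y_{n'}$ of $\cO(Y_1)$ vanishing at $x$, such that $y_1$ defines $\cE$, the functions $y_1,\dots,y_n$ are local parameters at $x$, and $y_i\in\mathfrak m_x^2$ for $i>n$. For $i>n$ we have relations $y_i=Q_i(y)$, where the polynomial $Q_i$ has no constant or linear term.

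Put $y'_i=z^{-j}y_i$ with $j\gg0$. The relations take the form $y_i'=zQ_i'(y')$ with $Q'_i\in\cO_{B,o}[y']$. They define a scheme with special fiber $\bA^n$, smooth along that fiber. The closure of $Y_1$ has the same dimension and meets the special fiber, so it is the component containing that fiber. On it, $y_1'=0$ is a smooth relative divisor containing the section $x$. Glue this closure to $\cY$ along $Y_1$ and spread out. The result is separated, because $Y_1$ is the whole generic fiber of the piece we have added.

For the last assertion, choose $Y_1$ to map into an affine neighborhood of $(\psi\circ x)(o)$. For $j\gg0$ the coordinates of this neighborhood pull back to regular functions which are constant on the special fiber.
\end{proof}

\section{Very free affine lines}\label{sec:lines}

\subsection{Contact orders}\label{ss:contact}
Let $X$ be log Fano of type $\sigma$. An {\em $\bA^1$-curve} is a morphism $\varphi:\PP^1\to X$ with $\varphi(\bA^1)\subset U$. It is {\em very free} if $\varphi^*T^{\log}_X$ is ample. Its {\em contact order} $c\in\sigma\cap N$ is defined by $\langle m,c\rangle=\ord_\infty\varphi^*s_m$. Thus $c=0$ means $\varphi(\PP^1)\subset U$, and $c$ is interior to $\sigma$ exactly when $\varphi(\infty)\in W$.

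Suppose $c\neq0$, and let $\tau$ be the smallest face containing $c$. The ray through $c$ defines a morphism $[\bA^1/\Gm]\to\cA_\sigma$. The pullback of $X$ is a smooth variety
\[X(c)=U\sqcup E_c,\]
where $E_c$ is a smooth divisor, and a torsor under a split torus over the interior of $X_\tau$. The curve $\varphi$ lifts to $X(c)$, with $\varphi^*E_c=\ell[\infty]$ for some $\ell>0$.

If $\varphi$ is very free, its deformations with contact order $c$ are unobstructed. Their evaluation at two points of $\bA^1$ is smooth, so $U$ is $\bA^1$-connected. If $c\ne0$, their evaluation at $\infty$ is a smooth morphism to $E_c$, so their endpoints fill a dense open subset of $E_c$.

\begin{theorem}\label{Th:lines}
Let $X$ be log Fano of type $\sigma$ and dimension $n>0$, with $\cO(U)^*=k^*$. Then $X$ has a very free $\bA^1$-curve whose contact order is interior to $\sigma$.
\end{theorem}

We first find some very free $\bA^1$-curve, and then improve its contact order twice. The hypothesis and the conclusion are unaffected by extension of algebraically closed fields, so until \S\ref{ss:interior} we take $k=\CC$.

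\subsection{A gluing lemma}
Affine lines are produced from jets in \cite{GX, CT1}. We need very free ones, and obtain them by a different construction, which solves a nonlinear Cousin problem near a constant map.

\begin{lemma}\label{lem:glue}
Let $Y$ be a smooth variety, $E\subset Y$ a smooth irreducible divisor, and $g:Y\smallsetminus E\to U$ a morphism. Suppose there are holomorphic coordinates $(z,t,x)\in\CC\times\CC\times\CC^n$ centered at a point of $E=\{z=0\}$, and holomorphic coordinates on an open subset of $U$, such that
\begin{enumerate}
\item $g(z,0,x)=x$, and
\item the coefficients of the negative powers of $z$ in $\xi(z)=\partial_tg(z,0,0)$ span $\CC^n$.
\end{enumerate}
Then $X$ has a very free $\bA^1$-curve whose contact order $c$ is given by $\langle m,c\rangle=\ord_E g^*s_m$.
\end{lemma}

\begin{proof}
Rescale $z$ so that the chart contains $\{|z|\le1\}\times\{0\}$. Let $\fW$ be the Banach algebra of absolutely convergent Fourier series on $|z|=1$. Let $\fW_+$ and $\fW_-$ be the subalgebras of series in nonnegative and in nonpositive powers of $z$. On a neighborhood of $0$ in $\fW_+\times\fW_+^n\times\fW_-^n$, consider the holomorphic map
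\[\Psi(t,x,y)=\bigl(g(z,t(z),x(z))-y(z),\ t(0),\ x(0),\ y(\infty)\bigr)\in\fW^n\times\CC\times\CC^n\times\CC^n.\]
It sends $0$ to $0$, and its derivative there is
\[(t,x,y)\mapsto\bigl(t\xi+x-y,\ t(0),\ x(0),\ y(\infty)\bigr).\]
This is surjective. Indeed, by (2) we can choose a polynomial $t$ with prescribed $t(0)$ such that $t\xi$ has any prescribed constant term. The positive coefficients of $x$ and the negative coefficients of $y$ then give the remaining terms. By the Lyusternik--Graves theorem, the image under $\Psi$ of any neighborhood of $0$ contains a neighborhood of $0$.

Fix a point $(0,t_0,x_0)\in E$ close to the origin at which $g$ extends to a morphism to $X$. Near this point, $g^*u^m$ is $z^{\langle m,c\rangle}$ times a unit. For each small $y_0\in\CC^n$, solve $\Psi(t,x,y)=(0,t_0,x_0,y_0)$. The maps $g(z,t(z),x(z))$ on $|z|\le1$ and $y(z)$ on $|z|\geq1$ agree on the circle. They glue to a holomorphic, hence algebraic, map $\varphi:\PP^1\to X$. In the coordinate $w=1/z$ it is an $\bA^1$-curve with contact order $c$, and $\varphi(0)=y_0$. The point $\varphi(\infty)$ and the leading coefficients of the $\varphi^*u^m$ at $\infty$ do not depend on $y_0$.

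The $\bA^1$-curves with these data at $\infty$ are parametrized by countably many varieties, so on one of them evaluation at $0$ is dominant. Tangent vectors to this variety give sections of $\varphi^*T^{\log}_X$ vanishing at $\infty$. By generic smoothness, for a general member $\varphi$ the sections of $\varphi^*T^{\log}_X(-1)$ generate the fiber at $0$. Hence $\varphi^*T^{\log}_X$ is ample.
\end{proof}

\subsection{The case of an unspecified contact order}\label{ss:some}
Let $f:C\to\tX$ be the curve of Proposition \ref{prop:ample}. Put $C^\circ=f^{-1}(U)$, and choose $b\in C^\circ$ with a local parameter $t$. We first make $f$ more positive, by Mori's method of composing with Frobenius.

Spread all the data out over a smooth $\ZZ$-subalgebra $\Lambda\subset\CC$, so that $\tD=\sum\tD_i$ has relative simple normal crossings and $f^*T^{\log}_{\tX}$ is ample on every fiber. Reduce at a closed point, whose residue field has $q$ elements, and let $f_j$ be the composite of $f$ with the $q^j$-th power Frobenius of the curve. An ample bundle on a smooth curve in characteristic $p$ is $p$-ample \cite[Proposition 7.3]{Hartshorne}: its high Frobenius pullbacks remain globally generated after twisting by any fixed line bundle. Hence $H^1(f_j^*T^{\log}_{\tX}(-2b))=0$ for $j\gg0$.

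By \S\ref{ss:deform}, the scheme of maps $f':C\to\tX$ with $f'^*\tD_i=q^jf^*\tD_i$ for all $i$ is smooth over $\Lambda$ at $f_j$. So it has complex points at which the same $H^1$ vanishes. We obtain a complex variety $\cM$ of maps $C^\circ\to U$ for which the morphism
\[\cM\to TU,\qquad f'\mapsto\bigl(f'(b),\partial_tf'(b)\bigr)\]
to the total space of the tangent bundle is dominant.

Choose an open subset $U_0\subset U$ with \'etale coordinates $x$, so that $TU_0=U_0\times\CC^n$. For $\zeta\in\CC^n$ define
\[\gamma:U_0\times\Gm\to TU_0,\qquad\gamma(x,\epsilon)=\bigl(x,\ \zeta+(\epsilon^{-1},\epsilon^{-2},\dots,\epsilon^{-n})\bigr).\]
Choose $\zeta$ so that the image of $\gamma$ meets a dense open subset contained in the image of $\cM$. Then $\gamma$ lifts to $\cM$ over a finite extension of the function field of $U_0\times\bA^1$. Normalize $U_0\times\bA^1$ in this extension, and let $H$ be a small neighborhood of the generic point of a divisor $H_0$ over $\epsilon=0$. We may assume that $H$ is smooth, that $H_0\to U_0$ is \'etale, and that the lift is a morphism $H\smallsetminus H_0\to\cM$. At a point of $H_0$ there are holomorphic coordinates $(z,x)$ with $\epsilon=z^e$ for some $e>0$.

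Put $Y=H\times C^\circ$ and $E=H_0\times C^\circ$, and let $g$ be the evaluation map. Then $g(z,0,x)=x$ and $\xi=\zeta+(z^{-e},\dots,z^{-ne})$. Lemma \ref{lem:glue} gives a very free $\bA^1$-curve.

\subsection{The case of a nonzero contact order}\label{ss:nonzero}
Suppose $\sigma\ne0$ and the curve just constructed has contact order $0$. It is then a very free rational curve contained in $U$. Deforming a double cover of it, we get a variety $\cM$ of maps $\varphi:\PP^1\to U$ for which
\[\cM\to TU\times U,\qquad\varphi\mapsto(\varphi(0),\varphi'(0),\varphi(1))\]
is dominant. Choose a point $(x_0,v_0,y_0)\in TU_0\times U$ in a dense open subset contained in the image. Choose a smooth curve $\Gamma\to X$ with a point mapping to $y_0$ and a point $y_1$ mapping into $D$. After shrinking $\Gamma$, there is a regular function $\epsilon$ on it with value $1$ at the first point and $0$ at $y_1$. Put $\zeta=v_0-(1,\dots,1)$.

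We repeat the construction of \S\ref{ss:some} for the rational map $(x,y)\mapsto(\gamma(x,\epsilon(y)),y)$ on $U_0\times\Gamma$, with $H_0$ lying over $U_0\times\{y_1\}$. This gives curves $\varphi_h$, $h\in H\smallsetminus H_0$, such that $\varphi_h(1)$ specializes into $D$ along $H_0$. For $j>0$ put
\[Y=H\times\bA^1,\qquad E=H_0\times\bA^1,\qquad g(h,t)=\varphi_h\Bigl(\frac{t}{t+\epsilon^j}\Bigr).\]
This is a morphism $Y\smallsetminus E\to U$, since $\varphi_h$ maps all of $\PP^1$ into $U$. It has $\xi=z^{-ej}\bigl(\zeta+(z^{-e},\dots,z^{-ne})\bigr)$, so Lemma \ref{lem:glue} applies.

At the generic point of $E$, the argument of $\varphi_h$ is congruent to $1$ modulo $\epsilon^j$. In an affine chart of $X$ around the image of $y_1$, the coordinates of $\varphi_h$ are rational functions over the valued field $\CC(H)$ which are regular at $1$, and hence continuous there. So for $j\gg0$ the divisor $E$ maps to the image of $y_1$, which lies in $D$. The resulting very free $\bA^1$-curve has nonzero contact order.

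\subsection{The case of an interior contact order}\label{ss:interior}
We now move the endpoint into $W$.

\begin{proof}[Proof of Theorem \ref{Th:lines}]
We use induction on $n$, over all algebraically closed fields of characteristic zero. If $\sigma=0$ we are done by \S\ref{ss:some}. Otherwise there is a very free $\bA^1$-curve with contact order $c\neq0$, by \S\ref{ss:nonzero}. Let $\tau$ be the smallest face containing $c$. We may assume $\tau\ne\sigma$. Let $E_c^\circ\subset E_c$ be a dense open set of endpoints of very free $\bA^1$-curves with contact order $c$.

The stratum $X_\tau$ is log Fano of type $\sigma/\tau\neq0$, and has dimension less than $n$. Apply \S\ref{ss:fibers} to it. The geometric generic fiber has nonzero cone, hence positive dimension, and it has no nonconstant units by Proposition \ref{prop:fibers}. By induction it has very free $\bA^1$-curves ending in its smallest stratum, which maps to $W$. Therefore a general point of $X_\tau$ lies on an $\bA^1$-curve $\psi$ of $X_\tau$ with $\psi(\infty)\in W$. Torsors under split tori are trivial on $\bA^1$, so $\psi$ lifts to a map $x:\bA^1\to E_c$ whose image meets $E_c^\circ$.

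View $x$ as a section of $E_c\times\bA^1\subset X(c)\times\bA^1$. By Lemma \ref{lem:fill} these extend to $\cE\subset\cY$ over $\PP^1$, with a morphism $\cY\to X$ which contracts $\cY_\infty$ to $\psi(\infty)$. Apply Proposition \ref{prop:comb} with $o=\infty$ and $\deg\Xi=2$. We get a section $s$ with $s^*\cT$ ample. Its image $\varphi$ in $X$ is an $\bA^1$-curve with $\varphi(\infty)=\psi(\infty)\in W$.

The preimage of $D$ in $\cY$ is supported on $\cE\cup\cY_\infty$, so the forms $\dlog u^m$ pull back to sections of $\cT^\vee$. This gives a homomorphism $s^*\cT\to\varphi^*T^{\log}_X$ which is an isomorphism over $\bA^1$. Hence $\varphi$ is very free.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:structure}]
By Lemma \ref{lem:basic}, Proposition \ref{prop:fibers} and Theorem \ref{Th:lines}, the geometric generic fiber of $X^\natural\to T$ is irreducible and has a very free $\bA^1$-curve. Both properties spread out to the general fiber, whose interior is then $\bA^1$-connected by \S\ref{ss:contact}. Finally, $M_0$ is the group of relations among the components of $D$ in $\Pic X$, and $a$ is constant on every affine line.
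\end{proof}

\begin{remark}
The proof applies to every log Fano variety of type $\sigma$. Ampleness cannot be weakened to nef and big. Let $L$ be an ample line bundle on an abelian variety, $X=\PP(\cO\oplus L)$, and $D$ the section with negative normal bundle. Then $-(K_X+D)$ is nef and big, and $U$ has no nonconstant units, but $U$ is not $\bA^1$-connected.
\end{remark}

\section{The case of a family over a curve}\label{sec:density}

\subsection{Setup}
Let $(X,D)$ and $(\cX,\cD)$ be as in Theorem \ref{Th:density}. We use the following consequence of \cite{GHS} and \cite[IV.6.10]{Kollar}. A projective family over $B$ whose generic fiber is smooth and rationally connected has a section through any prescribed points in finitely many distinct smooth fibers. In particular the rational points of the generic fiber are dense. This settles the case $D=0$, so we assume $D=D_1+\dots+D_r$ with $r>0$.

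By Lemma \ref{lem:basic}, $X_{\overline F}$ is log Fano of type $\sigma=\RR_{\ge0}^r$. In particular admissible sets exist. The morphism to $\cA_\sigma$ is defined over $F$. A line bundle on $X$ which is trivial over $\overline F$ is trivial, so the units $g_m$ and the morphism $a:U\to T$ can be taken over $F$, with $T$ split.

Apply Theorem \ref{Th:lines} to the geometric generic fiber in Proposition \ref{prop:fibers}. The resulting contact order $c$ is interior to $\sigma$ and annihilates $M_0$. So $a$ extends to $X(c)$, and $E_c$ is a torus torsor over $W$ which maps smoothly onto $T$. By spreading out and \S\ref{ss:contact}, there is a dense open subset $E_c^\circ\subset E_c$ with the following property. For $x\in E_c^\circ(\overline F)$, the fiber of $X(c)\to T$ through $x$ is smooth and irreducible, and contains an $\bA^1$-curve which ends at $x$ and is very free in that fiber.

Let $S$ be admissible, and put $B^\circ=B\smallsetminus S$. Over $B^\circ$ the closures $\cD_i$ define a smooth morphism $\cX\to\cA_\sigma$. As in \S\ref{ss:contact} we obtain a nonsingular variety $\cX(c)=(\cX\smallsetminus\cD)\sqcup\cE_c$ over $B^\circ$. Here $\cE_c$ is a torus torsor over $\cW=\bigcap\cD_i$. It is the quotient by $\Gm$ of the $\Gm^r$-torsor attached to the line bundles $\cO(\cD_i)|_\cW$.

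\begin{proposition}\label{prop:criterion}
Suppose the points of $E_c(F)$ which extend to sections $B^\circ\to\cE_c$ are Zariski dense in $E_c$. Then the $S$-integral points are Zariski dense in $X$.
\end{proposition}

\begin{proof}
Let $x\in E_c^\circ(F)$ extend to such a section. Let $w$ be its image in $\cW$, and $t=a(x)\in T(F)$. A morphism from a nonsingular variety to $B^\circ$ is smooth along any section. So $\cX$ and $\cW$ are smooth over $B^\circ$ along $w$.

Let $b\in B^\circ$, with uniformizer $z$. Near $w(b)$ the fiber of $\cX$ is smooth, so for $m\in M_0$ the function $g_m$ is the product of $u^m$, a power of $z$, and a unit. Hence $g_m/g_m(x)$ is a unit on $\cX(c)$ near $x(b)$. On the fiber of $\cE_c\to\cW$ through $x(b)$ it restricts to a multiple of the character $m$. These units therefore define a morphism to $T\times B^\circ$ which is smooth along $x$, as is its restriction to $\cE_c$.

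It follows that the closure in $\cX(c)$ of the fiber of $X(c)$ over $t$ is smooth over $B^\circ$ along $x$, and so is its intersection with $\cE_c$. Let $\cY$ be the open subset of this closure where both are smooth, and put $\cE=\cY\cap\cE_c$. Extend them over $B$ by Lemma \ref{lem:fill}. Apply Proposition \ref{prop:comb} with $o\in S$ and with $\Xi$ a point $b\in B^\circ$.

We obtain a section $s$ which meets $\cE$ only at $o$. Its deformations with $s^*\cE$ fixed are unobstructed, and their evaluation at $b$ is smooth. So they sweep out a dense subset of $\cY$. Over $B^\circ$ they are sections of $\cX\smallsetminus\cD$, so they are $S$-integral points. Thus the $S$-integral points are dense in $U_t$. As $x$ varies, $t$ runs over a dense subset of $T$, and the proposition follows.
\end{proof}

\subsection{The case of a smooth boundary or a rational base}
The set $W(F)$ is dense in $W$, since $W$ is Fano or a point. Each of its points extends to a section $B^\circ\to\cW$.

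If $D$ is smooth, then $r=1$ and $\cE_c=\cW$. If $B=\PP^1$, then $\Pic B^\circ=0$, so every section of $\cW$ lifts to $\cE_c$. The translates of a lift by $k$-points of the torus are dense in the corresponding fiber of $E_c\to W$. In both cases Proposition \ref{prop:criterion} applies. This proves Theorem \ref{Th:density}(2).

\subsection{The general case}
Start with any admissible set $S_0$. By the argument just given, it is enough to find $S\supset S_0$ and a dense set of points $w\in W(F)$ such that all the bundles $w^*\cO(\cD_i)$ are trivial on $B\smallsetminus S$.

Extend the component of $\cW$ which dominates $B\smallsetminus S_0$ to a nonsingular model $\overline\cW\to B$, and extend the bundles $\cO(\cD_i)|_\cW$ to line bundles $\cN_i$ on it. After enlarging $S_0$ we may take this model to be projective. Let $g$ be the genus of $B$. Choose $j>rg$ and distinct points $b_1,\dots,b_j\in B$ over which $\overline\cW$ is smooth. There is a variety $\cM$ of sections of $\overline\cW$ for which the evaluation
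\[\cM\to\overline\cW_{b_1}\times\dots\times\overline\cW_{b_j}\]
is dominant. Indeed, the scheme of sections has countably many components, and over an uncountable algebraically closed extension of $k$ every point of the product is attained.

The morphism $\cM\to(\Pic B)^r$, $w\mapsto(w^*\cN_i)_i$, has image of dimension at most $rg$. So a general fiber has a component $\cM'$ whose image in the product has codimension at most $rg$. Since $rg<j$, this component dominates at least one factor. The sections in $\cM'$ are therefore dense in $\overline\cW$. The line bundles $w^*\cN_i$ are the same for all $w\in\cM'$. We take for $S$ any finite set containing $S_0$ on whose complement these $r$ line bundles are trivial. This proves Theorem \ref{Th:density}(1). \qed

\begin{remark}
When $g>0$ and $r>1$, an admissible set need not suffice. Let $\cX=\PP(\cO\oplus\cO\oplus L)$ over $B$, and let $\cD$ consist of the two coordinate lines corresponding to the last two summands. Every nonempty finite set $S$ is admissible, but an $S$-integral point trivializes $L$ on $B\smallsetminus S$.
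\end{remark}

\end{document}
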